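\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Zaremba's conjecture for simultaneous approximation]{Bounded divergent orbits and Zaremba's conjecture for simultaneous approximation}
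\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Zaremba's conjecture for simultaneous approximation in every dimension $d\ge2$: there is $c>0$ such that every integer $q$ is the denominator of a rational vector $p/q$ with $k\|kp/q\|^d\ge c$ for all $1\le k<q$.

We also count the numerators. For every large $q$ there are $q^{d-(\theta+o(1))c}$ of them, where $\theta=2^d/\zeta(d+1)$ and $o(1)\to0$ as $c\to0$. The proof joins two bounded orbit segments in the space of lattices into one divergent orbit, by solving $v\cdot w=q$ in thin sets of integer vectors.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Badly approximable rational vectors}
We first state our results in Diophantine terms. Let $|\cdot|$ be the supremum norm, and let $\|x\|$ be the distance from $x\in\R^d$ to $\Z^d$. For $q\ge1$ and $c>0$ put
\[
\cZ_d(q,c)=\bigl\{p\in(\Z/q\Z)^d:\ k\,\|kp/q\|^d\ge c\ \text{ for all }1\le k<q\bigr\}.
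\]
If $p\in\cZ_d(q,c)$, then $p/q$ has exact denominator $q$ and is badly approximable by all rational vectors of smaller denominator. In particular, for \emph{every} $N\le q$ the points $kp/q$, $0\le k<N$, are $(c/N)^{1/d}$-separated in the torus. This is best possible up to the constant.

\begin{theorem}\label{thm:Z}
For every $d\ge2$ there is $c>0$ such that $\cZ_d(q,c)\neq\emptyset$ for all $q\ge1$.
\end{theorem}

Theorem~\ref{thm:Z} follows from a count which is valid for each individual denominator. Put $\theta=2^d/\zeta(d+1)$.

\begin{theorem}\label{thm:count}
Let $d\ge2$ and $\delta>0$. There is $c_0>0$ such that for every $0<c<c_0$ and all $q\ge q_0(d,\delta,c)$,
\[
q^{\,d-(\theta+\delta)c}\ \le\ \#\cZ_d(q,c)\ \le\ q^{\,d-(\theta-\delta)c}.
\]
\end{theorem}

\begin{remark}
Badly approximable real vectors form a set of full dimension \cite{Sch}. When the approximation constant $c$ is fixed, the dimension is $\Delta=d-\frac d{d+1}\theta c+o(c)$. This is due to Hensley \cite{Hen} for $d=1$ and to Simmons \cite{Sim} in general; see also \cite{BrK}. So, to first order in $c$, the exponent in Theorem~\ref{thm:count} is $(1+\frac1d)\Delta-1$. This is the value one expects if the good rational vectors are shared evenly among the denominators. We do not determine the exact exponent for a fixed $c$.
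\end{remark}

\subsection{Relation to Zaremba's conjecture}
For $d=1$, membership in $\cZ_1(q,c)$ means that the partial quotients of $p/q$ are at most about $1/c$. The statement of Theorem~\ref{thm:Z} is then Zaremba's conjecture \cite{Za}. Bourgain and Kontorovich \cite{BK} proved it for almost all $q$, and David and Shapira \cite{DS1} showed that $\#\cZ_1(q,c)=o(q^{1-\eps})$ for some $\eps=\eps(c)>0$.

Two recent preprints, which build on \cite{MMS}, address the full conjecture: Shkredov \cite{Sh} for a class of denominators that includes the primes, and Zhang \cite{Zh} for all denominators. Shkredov finds $q^{2\Delta_M-1-o(1)}$ numerators with partial quotients at most $100M$, where $\Delta_M$ is the dimension belonging to the bound $M$. Because of the factor $100$, this does not give the lower bound of Theorem~\ref{thm:count} for $d=1$.

We neither use nor recover these results, and our method does not apply when $d=1$. We are not aware of an earlier proof of Theorem~\ref{thm:Z} for any $d\ge2$.

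\subsection{Divergent orbits}
Put $n=d+1$, $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$ and $X=\Gamma\backslash G$. The coset $\Gamma g$ is identified with the lattice $\Z^ng$, and $\lambda(x)$ is the length of a shortest nonzero vector of $x\in X$. For $t\in\R$ and $s\in\R^d$ let
\[
a(t)=\begin{pmatrix}e^{-t}&0\\0&e^{t/d}I_d\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&I_d\end{pmatrix}.
\]
The lattice $\Gamma u_{p/q}a(t)$ consists of the vectors $(ke^{-t},(kp/q+m)e^{t/d})$ with $(k,m)\in\Z\times\Z^d$. It leaves every compact set as $t\to-\infty$ and as $t-\log q\to\infty$. On the other hand, for $c\le1$,
\begin{equation}\label{eq:dani}
p\in\cZ_d(q,c)\quad\Longrightarrow\quad\lambda(\Gamma u_{p/q}a(t))\ge c^{1/n}\quad(0\le t\le\log q).
\end{equation}
Indeed, nonzero vectors with $k=0$ or $|k|\ge q$ have length at least $1$ in this range. For the others, the $n$-th power of the length is at least $|k|\,\|kp/q\|^d$.

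\begin{corollary}
For $n\ge3$ there is a compact set $K\subset X$ such that, for every $q$, some $p$ with $\gcd(p,q)=1$ satisfies $\Gamma u_{p/q}a(t)\in K$ for all $t\in[0,\log q]$.
\end{corollary}

The situation for the full diagonal group is very different. David and Shapira \cite{DS2} proved that for $n\ge3$ only $O(q^\eps)$ of the corresponding truncated orbits stay in a given compact set.

\subsection{An adelic viewpoint}
The main tool is a theorem on the equation $v\cdot w=q$ in thin sets of vectors. Thinness is measured at all places at once.

Let $\cP$ be the set of primitive vectors in $\widehat\Z^n$, with its $\SL_n(\widehat\Z)$-invariant probability measure. A \emph{profile} is a probability measure $\nu$ on $\R^n$ with a smooth density that is compactly supported in $\R^n\setminus\{0\}$. We also write $\nu$ for the product measure on $\R^n\times\cP$. Let $\be=(1,0,\dots,0)^T$. Fix an integer $\ell\ge1$ and a number $\eta_0>0$; in \S\ref{sec:dyn} they are chosen in terms of $n$.

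\begin{definition}
\begin{enumerate}
\item A function $\Theta$ on $\R^n\times\cP$ is \emph{$U$-simple} if $\Theta=\sum_{r\le U}\Theta_r$, where $\Theta_r(x,z)$ depends only on $x$ and $z\bmod r$, and $\sum_r\sup_z\|\Theta_r(\cdot,z)\|_{C^\ell}\le U$.
\item Let $\alpha$ be a measure on the primitive vectors $v\in\Z^n$ with $v/V\in\supp\nu$. We view it on $\R^n\times\cP$ through $v\mapsto(v/V,v)$. It is \emph{$(\eps,M)$-regular at scale $V$ with profile $\nu$} if $\alpha(v)\le V^{\eps-n}$ for all $v$, and
\begin{equation}\label{eq:reg}
\alpha(\Theta)\le MU^\eps\bigl(\nu(\Theta)+U^{-1}\bigr)
\end{equation}
for all $2\le U\le V^{\eta_0}$ and all $U$-simple $\Theta\ge0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:dot}
Let $n\ge3$. There are $\eta,\eps_0>0$, depending only on $n,\ell,\eta_0$, with the following property. Let $\nu_1,\nu_2$ be profiles, with the first coordinate positive on $\supp\nu_1$. Let $0<\eps\le\eps_0$ and $M\ge1$, and let $q$ be large in terms of these data. Put $V=q^{(1+\eta)/2}$ and $W=q^{(1-\eta)/2}$. Suppose that $\alpha,\beta$ are $(\eps,M)$-regular at scales $V,W$ with profiles $\nu_1,\nu_2$, and set
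\[
P=\sum_{v\cdot w=q}\alpha(v)\beta(w).
\]
\begin{enumerate}
\item We have $P\ll1/q$.
\item Suppose also that both densities are positive at $\be$, that $M=1$, that $\alpha$ and $\beta$ have mass at least $1-\eps$, and that $\eps$ is small enough in terms of $\nu_1,\nu_2$. Then $P\gg1/q$.
\end{enumerate}
The implied constants depend only on $n,\nu_1,\nu_2,M$.
\end{theorem}

\subsection{Structure of the paper and outline of the proofs}
Theorem~\ref{thm:dot} is proved in \S\ref{sec:dot}. For $n=3$, the pointwise bilinear bound of the circle method is too weak, on the major arcs as well as on the minor arcs. On the minor arcs we take $V$ slightly larger than $W$ and fix the first coordinate $v_0$. Cauchy--Schwarz then leads to an incidence problem in the plane modulo $v_0$. On the major arcs we use orthogonality between different moduli. This step is an adelic version of the argument of Mattila and Sj\"olin \cite{MS} for distance sets.

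In \S\ref{sec:dyn} we show that orbits which leave the cusp and then stay bounded give rise to regular measures. The sets of such orbits are built by looking back a fixed time at each step, in the manner of Peres and Schlag \cite{PS}.

In \S\ref{sec:glue} we join an orbit of this kind to a time-reversed one. The result is the orbit of a rational vector with denominator $v\cdot w$, and Theorems~\ref{thm:Z} and~\ref{thm:count} follow. For $d=1$, cutting a continued fraction in two goes back to Heilbronn \cite{Hei}, and it also underlies \cite{BK,MMS}. A standard equidistribution lemma is proved in the appendix.

\section{Proof of the dot product theorem}\label{sec:dot}

We write $e(x)=e^{2\pi ix}$, $c_r$ for the Ramanujan sum, and $\sigma_0$ for the divisor function. Put
\[
H=V/W=q^\eta,\qquad D=H^{1/10},\qquad R=H^{C_1},\qquad Q=R^{14},
\]
where $C_1$ is a large absolute constant. We take $\eta$ so small that every fixed power of $Q$ used below is at most $\min(W,W^{\eta_0})$. We then take $\eps_0$ small in terms of $n$, $\ell$ and $\eta$. A quantity is \emph{negligible} if it is $O(q^{-j})$ for every $j$.

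We write $v=(v_0,v',v'')\in\Z\times\Z^2\times\Z^{n-3}$, and likewise for $w$. Note that $v_0\asymp V$ on the support of $\alpha$.

\subsection{A reduction}
Call $w$ \emph{good} if $|w'|\ge W/D$ and $\gcd(w')\le D$. Only $O(W^n/D)$ vectors of size $O(W)$ are not good.

If $w$ is primitive and $|w|\asymp W$, then $w^\perp\cap\Z^n$ has covolume $\asymp W$ and contains $n-1$ independent vectors of length $O(W)$. Hence $v\cdot w=q$ has $O(V^{n-1}/W)$ solutions $v=O(V)$. The vectors that are not good therefore contribute $O(q^\eps/D)=o(1)$, both to $qP$ and to the mass of $\beta$. We remove them. Regularity is preserved under restriction.

Put $A=V^{n-\eps}\alpha$ and $B=W^{n-\eps}\beta$. These functions are bounded by $1$, and
\[
P=q^{\eps-n}\sum_{v\cdot w=q}A(v)B(w).
\]
An error $O(q^{n-1}H^{-1/3})$ in this sum thus changes $qP$ by $o(1)$.

Let $\psi:\R^2\to[0,1]$ be smooth, equal to $1$ on $[-1,1]^2$ and supported in $[-2,2]^2$. For $\xi\in\T^2$ put
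\[
\fm(\xi)=\sum_b\psi\bigl(V(\xi-b)/R\bigr),
\]
where $b$ runs over the rational points of denominator at most $R$. There are $O(R^3)$ such points in $\T^2$, and the summands have disjoint supports. Define $A^\sharp$ by multiplying the Fourier transform of $A$ in the variable $v'$ by $\fm$, and put $A^\flat=A-A^\sharp$.

\subsection{The contribution of $A^\flat$}

\begin{proposition}\label{prop:flat}
We have $\sum_{v\cdot w=q}A^\flat(v)B(w)\ll q^{n-1}H^{-1/3}$.
\end{proposition}

We need an incidence estimate modulo an arbitrary integer.

\begin{lemma}\label{lem:inc}
Let $f_1,f_2:\Z^2\to\mathbb C$ be supported in $\{|y|\le Y\}$. For $s\ge1$ and $N\in\Z$,
\[
\sum_{y,y^*}f_1(y)f_2(y^*)\,c_s(\det(y,y^*)-N)\ll(s+Y)^2s^{-1/2}(s,N)^{1/2}\|f_1\|_2\|f_2\|_2 .
\]
\end{lemma}

\begin{proof}
Pushing $f_i$ forward to $(\Z/s\Z)^2$ multiplies its norm by $O(1+Y/s)$. On $(\Z/s\Z)^2$ the kernel is a product of two matrices. The first is $e(\det(y,y^*)/s)$, which has norm $s$. The second is $\sum_ae(-aN/s)\pi(a)$, where $\pi$ is the unitary action of $(\Z/s\Z)^\times$ by dilations. Its norm is at most the maximum over Dirichlet characters $\chi$ of $|\sum_a\chi(a)e(-aN/s)|$.

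This absolute value is constant on the orbit $N(\Z/s\Z)^\times$, which has $\varphi(s/(s,N))\ge\varphi(s)/(s,N)$ elements. The sum of its squares over all $N\bmod s$ is $s\varphi(s)$. It is therefore at most $(s\,(s,N))^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
The function $A^\sharp$ is the convolution of $A$, in the variable $v'$, with a kernel of $\ell^1$-norm $O(R^3)$ that decays rapidly beyond $V/R$. At negligible cost we truncate $A^\flat$ to a box $|v'|\ll V$.

Fix $v'',w''$ and put $N=q-v''\cdot w''$. For each $v_0$, the function $f(y)=A^\flat(v_0,y,v'')$ satisfies
\[
\|f\|_2\ll V,\qquad\|f\|_\infty\ll R^3,
\]
and $\hat f$ is negligible within distance $R/V$ of every rational point of denominator at most $R$. Put
\[
F(w_0,w')=\sum_{y:\ v_0w_0+y\cdot w'=N}f(y),\qquad\Sigma=\sum_{v_0}\sum_{w_0,w'}B(w)F(w_0,w').
\]
For good $w$ the sum defining $F$ has $O(HD^2)$ terms, so trivially $\Sigma\ll q^2R^4$. The proportion of pairs $(v'',w'')$ with $N=0$ is $O(1/V)$, so these pairs may be ignored. There are $O(q^{n-3})$ pairs in all. It thus suffices to show that $\Sigma\ll q^2H^{-1/3}$ when $N\ne0$.

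\emph{Step 1: Cauchy--Schwarz.} For good $w$ write $w'=g(z_2,-z_1)$, where $g\le D$, $z$ is primitive, and $W/D^2\le|z|\ll W$. Then $y\cdot w'=g\det(y,z)$, and
\[
\sum_{w_0\in\Z}|F(w_0,w')|^2=\sum_{k\in\Z}\sum_yf(y)\overline{f(y+kz)}\;\one[\,v_0\mid g\det(y,z)-N\,].
\]
The right side is nonnegative for every $z\ne0$, primitive or not, since it is a sum of squares indexed by cosets of $\Z z$.

Choose a smooth $\Phi$ with values in $[0,1]$ that equals $1$ on the above range of $z$, is supported in $W/2D^2\le|z|\ll W$, and has $j$-th derivatives $O((D^2/W)^j)$. Its Fourier transform on $\T^2$ satisfies $\|\hat\Phi\|_1\ll D^4$, and it is negligible at distance more than $D^3/W$ from $0$. We obtain
\begin{equation}\label{eq:CS}
|\Sigma|^2\ll VW^3\sum_{v_0}\ \sum_{g\le D}\ \sum_{|k|\ll HD^2}|T_k|,
\end{equation}
where
\[
T_k=\sum_{y,z\in\Z^2}\Phi(z)f(y)\overline{f(y+kz)}\;\one[\,v_0\mid g\det(y,z)-N\,].
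\]

\emph{Step 2: the term $k=0$.} Fix $y$. The admissible $z$, if there are any, form a coset of the lattice $\{z:v_0\mid g\det(y,z)\}$. In that case the index of this lattice is at least $v_0/(v_0,N)$. If its shortest nonzero vector has length $\lambda_1$, then the number of admissible $z=O(W)$ is
\[
\ll(v_0,N)W^2/V+W/\lambda_1+1 .
\]
A given $z$ with $0<|z|\le H$ belongs to the lattice for $O(VDH)$ values of $y$. So $\lambda_1>H$ for all but $O(VH^4)$ values of $y$. Using $\|f\|_\infty$ for these exceptions and $\|f\|_2$ for the rest, we get $T_0\ll(v_0,N)VW^2$. Hence
\begin{equation}\label{eq:T0}
\sum_{v_0}T_0\ll\sigma_0(N)V^2W^2 .
\end{equation}

\emph{Step 3: the terms $k\neq0$.} With $y^*=y+kz$ the congruence reads $kv_0\mid g\det(y,y^*)-kN$. Its indicator function is
\[
\frac1{|k|v_0}\sum_{s\mid kv_0}c_s\bigl(g\det(y,y^*)-kN\bigr).
\]

Suppose first that $s\le\sqrt R$. Open $c_s$ and fix $y^*$. Up to a factor of modulus one, the sum over $z$ takes the form
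\[
\sum_z\Phi(z)f(y^*-kz)e(z\cdot\xi_0)=\int_{\T^2}\hat f(\xi)\,e(-\xi\cdot y^*)\,\hat\Phi(k\xi+\xi_0)\,d\xi,\qquad\xi_0\in s^{-1}\Z^2 .
\]
The last factor is negligible unless $\xi$ lies within $D^3/W\le R/V$ of a rational point of denominator at most $|k|s\le R$. There $\hat f$ is negligible. So these $s$ make a negligible contribution.

For $s>\sqrt R$ we separate the variables by the identity
\[
\sum_z\Phi(z)\one[y^*-y=kz]=\int_{\T^2}\hat\Phi(k\xi)\,e(\xi\cdot(y-y^*))\,d\xi ,
\]
and apply Lemma~\ref{lem:inc} in the variables $gy$ and $y^*$. Since $s\ll H^2V$, this gives, up to a negligible error,
\[
T_k\ll H^{O(1)}V^3\sum_{s\mid kv_0,\ s>\sqrt R}s^{-1/2}(s,N)^{1/2},
\]
with an absolute constant in the exponent. A given $s$ divides $kv_0$ for $O(|k|V/s)$ values of $v_0$. Also
\[
\sum_{s>\sqrt R}s^{-3/2}(s,N)^{1/2}\ll\sigma_0(N)R^{-1/4}.
\]
If $C_1$ is large enough, the terms with $k\ne0$ therefore contribute $O(\sigma_0(N)V^2W^2)$ to the triple sum in \eqref{eq:CS}.

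Together with \eqref{eq:T0} this yields $|\Sigma|^2\ll\sigma_0(N)DV^3W^5=\sigma_0(N)q^4D/H$. As $0<|N|\ll q$, we have $\sigma_0(N)=q^{o(1)}$, and the proposition follows.
\end{proof}

\subsection{The contribution of $A^\sharp$}
From now on $x=v/V$ and $y=w/W$.

\begin{proposition}\label{prop:sharp}
We have $qP=(\alpha\times\beta)(J)+o(1)$, where, with $g=\gcd(w')$,
\[
J(v,w)=\sum_{\substack{r\le Q\\ r\le R\,(r,g)}}c_r(v\cdot w-q)\int_{-Q}^{Q}\psi(\tau y'/R)\,e(\tau(x\cdot y-1))\,d\tau .
\]
\end{proposition}

\begin{proof}
By the definition of $A^\sharp$,
\[
\sum_{v\cdot w=q}A^\sharp(v)B(w)=\int_\T\sum_{v,w}A(v)B(w)\,\fm(\omega w')\,e(\omega(v\cdot w-q))\,d\omega .
\]
The major arcs are the disjoint intervals $\omega=a/r+\tau/q$ with $(a,r)=1$, $r\le Q$ and $|\tau|\le Q$. On such an arc, the only rational point $b$ that can contribute to $\fm(\omega w')$ is $aw'/r$, whose denominator is $r/(r,g)$. Hence
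\[
\fm(\omega w')=\one[r\le R\,(r,g)]\;\psi(\tau y'/R),
\]
and the major arcs give exactly the stated term.

Off the major arcs, Dirichlet's theorem provides a reduced fraction $a/r$ with $Q<r\le q/Q$ and $|\omega-a/r|\le r^{-2}$. Vinogradov's bilinear estimate \cite[Ch.~13]{IK} states that, for coefficients bounded by $1$,
\[
\sum_{v_0\ll V,\ w_0\ll W}A_{v_0}B_{w_0}\,e(\omega v_0w_0)\ll q\Bigl(\frac1r+\frac1W+\frac rq\Bigr)^{1/2}\log q\ll qR^{-7}\log q .
\]
We apply it with all other coordinates fixed.

It remains to bound the measure of $\{\omega:\fm(\omega w')\neq0\}$ for good $w$. Multiplication by $g$ preserves the measure on $\T$, so we may replace $w'$ by the primitive vector $z=w'/g$. Suppose that $\omega_1z$ and $\omega_2z$ lie in the support of the same summand of $\fm$. Then $(\omega_1-\omega_2)z=j+O(R/V)$ with $j\in\Z^2$, and $\det(j,z)=O(R)$. The value of $\det(j,z)$ determines $j$ modulo $z$, and so confines $\omega_1-\omega_2$ to an interval of length $O(RD^2/q)$. The measure in question is therefore $O(R^3\cdot R\cdot RD^2/q)=O(R^6/q)$.

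Thus the minor arcs contribute $O(q^{n-1}R^{-1}\log q)$. We conclude by Proposition~\ref{prop:flat}.
\end{proof}

\subsection{Summing the major arcs}
Let $\mathsf T_r$ be the operator on $L^2(\cP)$ with kernel $c_r(z\cdot z'-q)$. Let $t_r$ be the multiplicative function supported on squarefree integers with $t_p=-c_p(q)/(p^n-1)$ at primes. Then $|t_r|\le r^{-2}$.

\begin{lemma}\label{lem:finite}
We have $\mathsf T_r1=t_r$. For every $U\ge1$ and every finite set $I$ of integers that are at least $U$, we have $\|\sum_{r\in I}\mathsf T_r\|\ll U^{-1/2}$.
\end{lemma}

\begin{proof}
The space $\cP$ and the operators $\mathsf T_r$ factor over the primes. At a prime $p$, let $\mathcal H_{p,k}$ be the space of functions of $z\bmod p^k$ that are orthogonal to the functions of $z\bmod p^{k-1}$, and let $\mathcal H_{p,0}$ be the constants. The operator $\mathsf T_{p^k}$ is self-adjoint and kills $\mathcal H_{p,j}$ for $j>k$.

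Let $k\ge1$ and let $z$ be primitive. Then $c_{p^k}(z\cdot z'-q)$ sums to zero as $z'$ runs over any coset of $p^{k-1}\Z^n$ modulo $p^k$. For $k\ge2$ this shows that $\mathsf T_{p^k}$ kills $\mathcal H_{p,j}$ for all $j<k$. For $k=1$, after removing the term $z'=0$, it shows that $\mathsf T_p1=t_p$.

Write $L^2(\cP)=\bigoplus_s\mathcal H_s$, where $\mathcal H_s=\bigotimes_p\mathcal H_{p,\operatorname{ord}_ps}$. By the above, every $\mathsf T_r$ preserves $\mathcal H_s$. On this space it vanishes unless $r=sj$ with $(j,s)=1$, and then it equals $t_j\mathsf T_s$.

The matrix $c_s(z\cdot z'-q)$ on $(\Z/s\Z)^n$ is a sum of $\varphi(s)$ Fourier matrices, each of norm $s^{n/2}$. There are at least $s^n/\zeta(n)$ primitive vectors modulo $s$. So $\|\mathsf T_s\|\ll s^{1-n/2}\le s^{-1/2}$. The norm of $\sum_{r\in I}\mathsf T_r$ on $\mathcal H_s$ is therefore
\[
\ll\sum_{j\ge U/s}|t_j|\,s^{-1/2}\le U^{-1/2}\sum_jj^{-3/2}.\qedhere
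\]
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $2\le U\le2Q$, let $I\subset[1,U]$ be a set of integers, and let $E\subset[-U,U]$ be measurable. Suppose that $I\cap[1,U/2]=\emptyset$ or that $E\cap[-U/2,U/2]=\emptyset$. Put
\[
K(v,w)=\sum_{r\in I}c_r(v\cdot w-q)\int_E\psi(\tau y'/R)\,e(\tau(x\cdot y-1))\,d\tau .
\]
Then $(\alpha\times\beta)(K)\ll U^{-1/8}$ for any $(\eps,M)$-regular $\alpha,\beta$ as in Theorem~\ref{thm:dot}.
\end{lemma}

\begin{proof}
Taking $\Theta=1$ in \eqref{eq:reg} shows that $\alpha$ and $\beta$ have bounded mass. We may therefore assume that $U$ is large.

We regard $K$ as an operator between $L^2(\nu_1)$ and $L^2(\nu_2)$. It is the tensor product of a real part and a finite part. By Plancherel's theorem the kernel $e(\tau x\cdot y)$ has norm $O(\min(1,|\tau|^{-n/2}))$. With Lemma~\ref{lem:finite} and $n\ge3$ this gives $\|K\|\ll U^{-1/2}$.

Define
\[
\Psi=\int K(\cdot,w)\,d\beta(w),\qquad\Psi'=\int K(v,\cdot)\,\overline{\Psi(v)}\,d\nu_1(v).
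\]
Both $|\Psi|^2$ and $|\Psi'|^2$ are $U_1$-simple with $U_1=U^C$, where $C=C(n,\ell)\ge1$. We have $\|\Psi\|_2^2=\beta(\Psi')$ and $\|\Psi'\|_2\le\|K\|\,\|\Psi\|_2$. Cauchy--Schwarz and \eqref{eq:reg} give
\[
\|\Psi\|_2^4\ll U_1^\eps\bigl(\|K\|^2\|\Psi\|_2^2+U_1^{-1}\bigr),\qquad|\alpha(\Psi)|^2\ll U_1^\eps\bigl(\|\Psi\|_2^2+U_1^{-1}\bigr).
\]
The first inequality yields $\|\Psi\|_2^2\ll U_1^\eps\|K\|^2+U_1^{(\eps-1)/2}$. The second then yields $|\alpha(\Psi)|\ll U_1^\eps\|K\|+U_1^{-1/8}\ll U^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dot}]
Let $U_0$ be a large constant, and let $J_0$ be the part of $J$ with $r,|\tau|\le U_0$. Cut the rest of $J$ into the ranges $U/2<\max(r,|\tau|)\le U$, where $U=2^jU_0$ and $j\ge1$.

If $U\le R$, the condition $r\le R\,(r,g)$ is automatic, and the range gives two kernels as in Lemma~\ref{lem:transfer}. If $U>R$, we first split $\beta$ into at most $D$ regular measures according to the value of $g$, and then apply the lemma. Since $DR^{-1/8}=o(1)$, Proposition~\ref{prop:sharp} gives
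\begin{equation}\label{eq:main}
qP=(\alpha\times\beta)(J_0)+O(U_0^{-1/8})+o(1).
\end{equation}
The kernel $J_0$ is bounded in terms of $U_0$, which proves (1).

We turn to (2). For large $q$ the factor $\psi$ equals $1$ in $J_0$, and $J_0$ is real. By Lemma~\ref{lem:finite}, as $U_0\to\infty$ we have, uniformly in $q$,
\[
(\nu_1\times\nu_2)(J_0)\longrightarrow\sigma\prod_p(1+t_p)\ge\sigma/\zeta(2).
\]
Here $\sigma$ is the value at $1$ of the density of $x\cdot y$ under $\nu_1\times\nu_2$. It is positive because both densities are positive near $\be$. Fix $U_0$ so large that this main term exceeds the error in \eqref{eq:main} by a positive constant.

It remains to replace $\alpha,\beta$ by $\nu_1,\nu_2$. Let $\Theta$ be real and $U_2$-simple, with $U_2$ bounded in terms of $U_0$ and the profiles. Apply \eqref{eq:reg} to $U_2\pm\Theta\ge0$ with $U=1/\eps$, and use $\alpha(1)\ge1-\eps$. This gives
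\[
|\alpha(\Theta)-\nu_1(\Theta)|\ll U_2\,\eps\log(1/\eps),
\]
and the same holds for $\beta$. Using this once in each variable, we see that $(\alpha\times\beta)(J_0)$ is as close as we wish to $(\nu_1\times\nu_2)(J_0)$ when $\eps$ is small.
\end{proof}

\section{Regular measures from bounded orbits}\label{sec:dyn}

In this section and the next, the letter $C$ and the constants in $O(\delta)$ depend only on $n$. Let $\mu$ be the invariant probability measure on $X$, and normalize Haar measure on $G$ accordingly. Let $O_\delta$ be the set of $g\in G$ for which all entries of $g-I$ and $g^{-1}-I$ are less than $\delta$ in absolute value.

The dual of the lattice $x=\Gamma g$ is $x^*=\Gamma g^{-T}$, so that $(xa(t))^*=x^*a(-t)$. Put $\lambda^*(x)=\lambda(x^*)$. By Minkowski's and Mahler's theorems, $\lambda\gg(\lambda^*)^d$.

\subsection{Two tools}
Let $\Gamma(r)$ be the principal congruence subgroup of level $r$. We write $\|f\|_\ell$ for the supremum of the derivatives of $f$ of order at most $\ell$ along a fixed basis of left-invariant vector fields.

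\begin{lemma}\label{lem:equi}
There are $\ell$, $\kappa>0$ and $C$, depending only on $n$, with the following property. Let $r\ge1$, $f\in C^\ell(\Gamma(r)\backslash G)$, $g\in G$ and $t\ge0$, and let $I\subset\R^d$ be a cube of side $\sigma\le1$ containing $0$. Then
\[
\Bigl|\frac1{|I|}\int_If(gu_sa(t))\,ds-\int f\Bigr|\le C\Bigl(\frac r{\sigma\lambda(\Gamma g)}\Bigr)^Ce^{-\kappa t}\|f\|_\ell,
\]
where $\int f$ is taken with respect to the invariant probability measure.
\end{lemma}

The proof is in the appendix. We also use the mean value formulas of Siegel \cite{Sie} and Rogers \cite{Ro} for primitive vectors, valid for $n\ge3$. Let $\Omega\subset\R^n$ be a bounded symmetric Borel set, and let $N(x)$ count the pairs $\pm y$ of primitive vectors of $x$ in $\Omega$. Then
\begin{equation}\label{eq:SR}
\int N\,d\mu=\frac{\vol\Omega}{2\zeta(n)},\qquad\int N(N-1)\,d\mu=\Bigl(\frac{\vol\Omega}{2\zeta(n)}\Bigr)^2 .
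\end{equation}

\subsection{Surviving cubes}
Fix a small $\delta>0$. Let $c$ be small in terms of $\delta$, and put $\rho=c^{1/n}$. Let $\Lambda$ be either $\lambda$ or $\lambda^*$. If $\Lambda=\lambda$, put $x^\natural=x$ and $y(t)=ya(t)$ for $y\in\R^n$. If $\Lambda=\lambda^*$, put $x^\natural=x^*$ and $y(t)=ya(-t)$. In both cases $\Lambda(xa(t))$ is the minimum of $|y(t)|$ over nonzero $y\in x^\natural$. The set
\[
\Omega(\rho,T)=\{y:\ |y(t)|<\rho\text{ for some }t\in[0,T]\}
\]
has volume $(2\rho)^n(1+T)$, by direct integration. Note that $(2\rho)^n/2\zeta(n)=\theta c$.

Fix $g_0\in G$ with $g_0\be=\be$, and write $x_s(t)=\Gamma g_0u_sa(t)$ for $s\in[0,1)^d$. The \emph{cubes of level $j$} are the dyadic subcubes of $[0,1)^d$ whose side lies in $(\frac12\delta e^{-nj/d},\delta e^{-nj/d}]$. We have
\begin{equation}\label{eq:conj}
a(-t)u_sa(t)=u_{se^{nt/d}}.
\end{equation}
So for $t\le j$, the function $s\mapsto\Lambda(x_s(t))$ varies by a factor $1+O(\delta)$ on each cube of level $j$. Call a cube of level $j$ \emph{tame} if $\Lambda(x_s(j))\ge\rho/10$ on it. After rescaling by \eqref{eq:conj}, Lemma~\ref{lem:equi} applies to a tame cube with $\sigma\asymp\delta$ and $\lambda(\Gamma g)\gg c$.

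We apply it to two kinds of sets. For $\rho_1,\rho_2\in[0,2\rho]$, let $Z(\rho_1,\rho_2)$ be the set of $x$ for which $x^\natural$ has a primitive vector in $\Omega(\rho_1,1)\setminus\Omega(\rho_2,0)$. Smooth its indicator function from above and from below by convolution at scale $c$. This changes the radii by factors $1+O(c)$, and gives functions with $\|f\|_\ell\ll c^{-C}$. By Lemma~\ref{lem:equi} and \eqref{eq:SR}, there is an integer $L\asymp\log(1/c)$ such that on a tame cube of level $i$, for $j\ge i+L$,
\begin{equation}\label{eq:one}
\operatorname{Prob}\bigl(x_s(j)\in Z(\rho_1,\rho_2)\bigr)=\frac{\vol(\Omega(\rho_1,1)\setminus\Omega(\rho_2,0))}{2\zeta(n)}+O(c^2).
\end{equation}
Here $s$ is uniform in the cube. The right side is $(1+O(\delta))\theta c$ if both radii are $(1+O(\delta))\rho$. It is at most $3\theta c$ if $(\rho_1,\rho_2)=(\rho,0)$. Formula \eqref{eq:one} also holds on the whole of $[0,1)^d$ for $j\ge L_0$, where $L_0\ge L$ depends on $g_0$. If $g_0=I$ we can and do take $L_0=L$.

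Next let $Z_2$ be the set of $x$ for which $x^\natural$ has two independent primitive vectors in $\Omega(2\rho,L+1)$. Smoothing at scale $ce^{-2L}$ replaces $2\rho$ by at most $3\rho$. So there is an integer $L'\asymp L$ such that on a tame cube of level $i$, for $j\ge i+L'$,
\begin{equation}\label{eq:two}
\operatorname{Prob}\bigl(x_s(j)\in Z_2\bigr)\ll c^2L^2 .
\end{equation}

Let $S_{L_0}$ be a union of cubes of level $L_0$ with Lebesgue measure $|S_{L_0}|\ge\frac12$. For $j\ge L_0$, let $S_{j+1}$ be the union of those cubes of level $j+1$ in $S_j$ that contain a point $s$ with $\Lambda(x_s(t))\ge\rho$ for all $t\in[j,j+1]$. Two properties are immediate.
\begin{enumerate}
\item[(a)] If $s\in S_j$ and $j>L_0$, then $\Lambda(x_s(t))\ge(1-O(\delta))\rho$ for $L_0\le t\le j$. In particular $S_j$ and $S_j\setminus S_{j+1}$ are unions of tame cubes, of levels $j$ and $j+1$ respectively.
\item[(b)] If $s\in S_{L_0}$ and $\Lambda(x_s(t))\ge\rho$ for $L_0\le t\le j$, then $s\in S_j$.
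\end{enumerate}

\begin{lemma}\label{lem:loss}
For all $j\ge L_0$ we have $|S_{j+1}|\ge(1-9\theta c)|S_j|$. For all large $j$ we have $|S_j\setminus S_{j+1}|=(1+O(\delta))\theta c\,|S_j|$. Consequently $|S_j|=e^{-(1+O(\delta))\theta cj}$ for large $j$.
\end{lemma}

\begin{proof}
If $s\in S_j\setminus S_{j+1}$, then $x_s(j)\in Z(\rho,0)$. When $j-L>L_0$, apply \eqref{eq:one} to the cubes of $S_{j-L}$. Otherwise apply it to $[0,1)^d$. By induction, and since $cL$ is small, in both cases the set we use has measure at most $3|S_j|$. This proves the first assertion. It follows that
\begin{equation}\label{eq:slow}
|S_{j-L-L'}|=(1+O(cL))|S_j|
\end{equation}
for large $j$.

By (a), a point $s\in S_j\setminus S_{j+1}$ in fact satisfies $x_s(j)\in Z(\rho,(1-C\delta)\rho)$. The upper bound in the second assertion now follows from \eqref{eq:one} and \eqref{eq:slow}.

For the lower bound let
\[
F=\bigl\{s:\ x_s(j)\in Z\bigl((1-C\delta)\rho,(1+C\delta)\rho\bigr)\bigr\},
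\]
with $C$ so large that $F\cap S_{j+1}=\emptyset$. By \eqref{eq:one},
\[
|F\cap S_{j-L-L'}|\ge(1-O(\delta))\theta c\,|S_j|.
\]
We show that almost all of this set lies in $S_j$. Consider $F\cap(S_i\setminus S_{i+1})$ for $j-L-L'\le i<j$.

If $i<j-L$, then \eqref{eq:one} shows that $F$ has relative measure $O(c)$ in $S_i\setminus S_{i+1}$. By \eqref{eq:slow}, these $i$ contribute $O(c^2L|S_j|)$ in total.

Now let $i\ge j-L$ and $s\in F\cap(S_i\setminus S_{i+1})$. Some primitive vector is shorter than $\rho$ at a time in $[j-L,j]$. The primitive vector responsible for $s\in F$ is longer than $\rho$ at time $j$ and shorter than $\rho$ at a later time. Since $t\mapsto|y(t)|$ is convex, it is longer than $\rho$ at all times before $j$. The two vectors are therefore independent, and $x_s(j-L)\in Z_2$. By \eqref{eq:two}, applied to the cubes of $S_{j-L-L'}$, these $i$ contribute $O(c^2L^2|S_j|)$ in total.

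Since $cL^2\le\delta$ for small $c$, the lemma follows.
\end{proof}

\subsection{The measures}
Let $\chi$ be a smooth compactly supported probability density on $G$. The map $g\mapsto g\be$ is a submersion, so it sends $\chi\,dg$ to a profile $\nu$. For large $t$ put $V=e^t$ and $S=S_{\lceil t\rceil}$, and define
\begin{equation}\label{eq:alpha}
\alpha(v)=\frac1{|S|}\int_S\ \sum_{\gamma\in\Gamma:\ \gamma\be=v}\chi\bigl(\gamma g_0u_sa(t)\bigr)\,ds .
\end{equation}
The first column of $\gamma g_0u_sa(t)$ is $v/V$. So $\alpha$ is supported on primitive $v$ with $v/V\in\supp\nu$.

\begin{proposition}\label{prop:regular}
There is $\eta_0=\eta_0(n)>0$ such that the following hold for all large $t$.
\begin{enumerate}
\item For each $v$, only $O(1)$ elements $\gamma$ contribute to \eqref{eq:alpha}, and $\alpha(v)\ll V^{-n}/|S|$. The constants depend on $\chi$ and $g_0$.
\item The measure $\alpha$ is $(Cc,M)$-regular at scale $V$ with profile $\nu$, where $M$ does not depend on $t$.
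\item Given $\eps>0$, if $c$ is small enough in terms of $\delta$, $\eps$ and $\chi$, then $\alpha$ is $(\eps,1)$-regular and has mass at least $1-\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $(\gamma,s)$ and $(\gamma',s')$ both contribute to $\alpha(v)$. The matrix $h=u_{-s}g_0^{-1}\gamma^{-1}\gamma'g_0u_{s'}$ fixes $\be$, and $a(-t)ha(t)$ is bounded. Hence the lower right $d\times d$ block of $h$ is bounded, and the first row of $h$ is $(1,O(e^{-nt/d}))$. So $\gamma^{-1}\gamma'$ lies in a finite set that does not depend on $t$. Once $\gamma'$ is chosen, $s'$ is confined to a set of measure $O(V^{-n})$. This proves (1). With Lemma~\ref{lem:loss} it also gives $\alpha(v)\le V^{Cc-n}$.

Let $\Theta=\sum_r\Theta_r\ge0$ be $U$-simple, and put
\[
f_r(g)=\sum_{\gamma\in\Gamma}\chi(\gamma g)\,\Theta_r(\gamma g\be,\gamma\be),\qquad f=\sum_rf_r\ge0 .
\]
The function $f_r$ is left $\Gamma(r)$-invariant, and $\sum_r\|f_r\|_\ell\ll_\chi U$. The map $\Gamma\to\SL_n(\Z/r\Z)$ is onto, and its image is transitive on the primitive vectors modulo $r$. Unfolding therefore gives $\int f_r=\nu(\Theta_r)$. Moreover, $\alpha(\Theta)$ is the average of $f(g_0u_sa(t))$ over $s\in S$.

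Let $j=\lfloor t\rfloor-\lceil C_2\log(U/c)+C_\chi\rceil$, where $C_2=C_2(n)$ and $C_\chi$ are large, and put $\eta_0=1/2C_2$. If $U\le V^{\eta_0}$ and $t$ is large, then $j>L_0$. By Lemma~\ref{lem:equi}, the average of $f(g_0u_sa(t))$ over each cube of $S_j$ differs from $\nu(\Theta)$ by at most $c/U$. Since $S\subset S_j$ and $f\ge0$,
\[
\alpha(\Theta)\le\frac{|S_j|}{|S|}\bigl(\nu(\Theta)+U^{-1}\bigr).
\]
By Lemma~\ref{lem:loss}, $|S_j|/|S|\le MU^{Cc}$ with $\log M\ll_\chi c\log(1/c)$. This proves (2). It also proves the first part of (3), because $U\ge2$.

Finally take $\Theta=1$ and $U=2$. Then $|S_j\setminus S|\ll_\chi c\log(1/c)|S|$, and $f$ is bounded in terms of $\chi$. Thus $\alpha(1)\ge1-O_\chi(c\log(1/c))$.
\end{proof}

\section{From dot products to rational vectors}\label{sec:glue}

Let $V,W$ be as in Theorem~\ref{thm:dot}, and put $t=\log V$ and $t^*=\log W$. Thus $t+t^*=\log q$. In each half of the proof, $\alpha$ is a measure \eqref{eq:alpha} for $\Lambda=\lambda$ at time $t$, and $\beta$ is one for $\Lambda=\lambda^*$ at time $t^*$. We denote the corresponding sets by $S$ and $S^*$. Lemma~\ref{lem:loss} gives
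\begin{equation}\label{eq:SS}
|S|\,|S^*|=q^{-(1+O(\delta))\theta c}.
\end{equation}

\subsection{The lower bound}
For both measures take $g_0=I$, and take $\chi$ supported in $O_\delta$ with $\chi(I)>0$. Let $S_L$ be the union of the cubes of level $L$ that contain an $s$ with $\Lambda(x_s(t'))\ge\rho$ for all $t'\in[0,L]$.

We check that $|S_L|\ge\frac12$. If $\Lambda=\lambda$ and $s\notin S_L$, then $k\|ks\|^d<c$ for some $1\le k\le e^L$. If $\Lambda=\lambda^*$ and $s\notin S_L$, then $|m|^d\|m\cdot s\|<c$ for some $m\in\Z^d$ with $0<|m|\le e^{L/d}$. Each of these events has measure $O(cL)$. With this choice of $S_L$, the inequality in (a) holds from time $0$ on.

\begin{lemma}\label{lem:glue}
The pairs $(v,w)$ with $\alpha(v)\beta(w)>0$ and $v\cdot w=q$ can be mapped injectively into $\cZ_d(q,(1-O(\delta))c)$.
\end{lemma}

\begin{proof}
Choose $s\in S$, $s^*\in S^*$ and $\gamma,\gamma^*\in\Gamma$ with $\gamma\be=v$ and $\gamma^*\be=w$, such that
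\[
g=\gamma u_sa(t)\in O_\delta,\qquad g_*=\bigl(\gamma^*u_{s^*}a(t^*)\bigr)^{-T}\in O_\delta .
\]
Then $w^Tg_*=W\be^T$. The integer vector $w^T\gamma$ is primitive, and its first coordinate is $v\cdot w=q$. Define $p$ by $w^T\gamma=(q,-p)$, and put
\[
\hat g=\gamma u_{p/q}a(t)=gu_\sigma,\qquad\sigma=(p/q-s)e^{nt/d}.
\]
We have $w^T\hat g=(q,0)a(t)=W\be^T$, and so $w^Tg=W(1,-\sigma)$. On the other hand $w^Tg=W\be^Tg_*^{-1}g$. Hence $\sigma=O(\delta)$.

It follows that $h=g_*^{-1}\hat g$ is $I+O(\delta)$ and has first row $\be^T$. Therefore $a(-t')ha(t')=I+O(\delta)$ for all $t'\ge0$. We now compare the orbit of $p/q$ with the two given orbits:
\begin{align*}
\Gamma u_{p/q}a(t')&=\Gamma u_sa(t')\cdot(I+O(\delta))&&(0\le t'\le t),\\
\Gamma u_{p/q}a(t+t')&=\bigl(\Gamma u_{s^*}a(t^*-t')\bigr)^*\cdot(I+O(\delta))&&(t'\ge0).
\end{align*}
By (a), $\lambda(\Gamma u_{p/q}a(t'))\ge\rho':=(1-O(\delta))\rho$ for $0\le t'\le\log q$.

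For later times, note that the lattice $\Z^ng_*a(t^*)=(\Gamma u_{s^*})^*$ consists of the vectors $(j-m\cdot s^*,m)$ with $(j,m)\in\Z\times\Z^d$. Those with $m=0$ are the multiples of $w^Tg_*a(t^*)=\be^T$. The others have length at least $1$ at all later times. Thus every $(k,m)\in\Z^n$ that is not a multiple of $(q,-p)$ satisfies
\[
\max\bigl(|k|e^{-t'},\ |kp/q+m|\,e^{t'/d}\bigr)\ge\rho'\qquad\text{for all }t'\ge0 .
\]
This applies whenever $1\le k<q$. Letting $t'$ decrease to $\log(k/\rho')$, we get $k\|kp/q\|^d\ge(\rho')^n$.

It remains to recover $(v,w)$ from $p\bmod q$. For small $\delta$, the condition $\gamma u_{p/q}a(t)=I+O(\delta)$ determines $\gamma$ from $p$. Then $v=\gamma\be$ and $w^T=(q,-p)\gamma^{-1}$. Replacing $p$ by $p+qm$ replaces $\gamma$ by $\gamma u_{-m}$, which changes neither $v$ nor $w$.
\end{proof}

The profile depends only on $\delta$, and its density is positive at $\be$. Choose $\eps$ as required by Theorem~\ref{thm:dot}(2), and then $c$ as required by Proposition~\ref{prop:regular}(3). Lemma~\ref{lem:glue} and Proposition~\ref{prop:regular}(1) now give
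\begin{equation}\label{eq:lower}
\#\cZ_d\bigl(q,(1-O(\delta))c\bigr)\ge\frac P{\max\alpha\cdot\max\beta}\gg q^{-1}\,V^n|S|\,W^n|S^*|=q^d|S|\,|S^*| .
\end{equation}

\subsection{The upper bound}
Here we reverse the construction. Implied constants in $\ll$ and $\gg$ may now depend on $c$ and $\delta$.

Every lattice has a basis whose first vector lies in the cone $\{b:b_0\ge|b_j|\text{ for }1\le j\le d\}$. So the compact set $\{\lambda\ge\rho\}$ is covered by finitely many sets $\Gamma g_iO_\delta$, where the first row of each $g_i$ lies in this cone.

Choose densities $\chi_i$ and $\chi_i^*$ that are bounded below on $g_iO_{C\delta}$ and $g_i^{-T}O_{C\delta}$ respectively, and supported in $g_iO_{2C\delta}$ and $g_i^{-T}O_{2C\delta}$. For small $\delta$, the first coordinate is positive on the support of the profile of $\chi_i$. In all the constructions below we take $S_{L_0}=[0,1)^d$.

Let $p\in\cZ_d(q,c)$, with $p/q\in[0,1)^d$. By \eqref{eq:dani} there are $i$ and $\gamma\in\Gamma$ with
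\[
\hat g=\gamma u_{p/q}a(t)\in g_iO_\delta .
\]
Put $v=\gamma\be$ and $w^T=(q,-p)\gamma^{-1}$. These vectors are primitive, $v\cdot w=q$, and $\hat g^{-T}\be=w/W$.

Let $\alpha$ be built from $\lambda$, $c$, $g_0=I$ and $\chi_i$. By \eqref{eq:dani} and (b), the cube of level $\lceil t\rceil$ containing $p/q$ lies in $S$. On this cube $\gamma u_sa(t)\in g_iO_{C\delta}$. Hence
\begin{equation}\label{eq:alow}
\alpha(v)\gg V^{-n}/|S| .
\end{equation}

Next choose $\gamma^*\in\Gamma$ with $\gamma^*\be=w$, and put $g'=(\gamma^*)^{-1}\hat g^{-T}a(-t^*)$. Then $g'\be=\be$, and
\[
\Gamma g'a(t')=\bigl(\Gamma u_{p/q}a(\log q-t')\bigr)^* .
\]
So $\lambda^*(\Gamma g'a(t'))\ge\rho$ for $0\le t'\le\log q$.

In particular $\lambda(\Gamma g')\gg1$. The lattice $\Z^ng'$ contains $\{0\}\times\Z^dh'$, where $h'\in\SL_d(\R)$ is the lower right block of $g'$. We may multiply $\gamma^*$ on the right by any element of $\Gamma$ that fixes $\be$. By Mahler's criterion we can thus arrange that $g'$ is bounded in terms of $c$. We can then write
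\[
g'=g_0u_{s^*}h,
\]
where $g_0$ fixes $\be$ and belongs to a finite set independent of $p$ and $q$, where $s^*\in[0,1)^d$, and where $h\in O_\delta$ is block diagonal and so commutes with $a(\cdot)$.

It follows that $\lambda^*(\Gamma g_0u_{s^*}a(t'))\ge(1-O(\delta))\rho$ for $0\le t'\le\log q$, and that $\gamma^*g_0u_{s^*}a(t^*)=\hat g^{-T}h^{-1}$. Let $\beta$ be built from $\lambda^*$, $(1-C\delta)c$, $g_0$ and $\chi_i^*$. As for \eqref{eq:alow}, we obtain $\beta(w)\gg W^{-n}/|S^*|$.

Only finitely many pairs $(i,g_0)$ occur. For fixed $i$, the vector $v$ determines $\gamma$ up to $O(1)$ choices, by Proposition~\ref{prop:regular}(1), and $\gamma$ and $w$ determine $p$. By Proposition~\ref{prop:regular}(2), Theorem~\ref{thm:dot}(1) applies when $c$ is small. It gives
\begin{equation}\label{eq:upper}
\#\cZ_d(q,c)\ll\sum_{i,g_0}V^n|S|\,W^n|S^*|\,P\ll q^d\max_{g_0}|S|\,|S^*| .
\end{equation}

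\begin{proof}[Proof of Theorems~\ref{thm:count} and~\ref{thm:Z}]
Combine \eqref{eq:SS}, \eqref{eq:lower} and \eqref{eq:upper}. For $c$ small in terms of $\delta$ and for large $q$ we get
\[
\#\cZ_d(q,c)=q^{d-(1+O(\delta))\theta c}.
\]
Since $\delta$ is arbitrary, this is Theorem~\ref{thm:count}.

In particular there are $c>0$ and $q_0$ such that $\cZ_d(q,c)\ne\emptyset$ for $q\ge q_0$. For $q<q_0$, the vector $(1,0,\dots,0)$ lies in $\cZ_d(q,q_0^{-d})$. This proves Theorem~\ref{thm:Z}.
\end{proof}

\appendix
\section{The proof of Lemma~\ref{lem:equi}}

We use Margulis's thickening argument, as in \cite{KM}, and keep track of the level. The input is the uniform decay of matrix coefficients for $\SL_n(\R)$ with $n\ge3$; see \cite{Co} and \cite[\S3]{KS}. It states that there are $\kappa_0>0$ and $\ell$ such that
\[
|\langle\pi(a(t))f_1,f_2\rangle|\ll e^{-\kappa_0t}\mathcal S_\ell(f_1)\mathcal S_\ell(f_2)\qquad(t\ge0)
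\]
for every unitary representation $\pi$ of $G$ with no nonzero invariant vectors. Here $\mathcal S_\ell$ is the Sobolev norm of order $\ell$, and the constants depend only on $n$. We apply this to the functions of mean zero in $L^2(\Gamma(r)\backslash G)$.

Let $P^-<G$ be the subgroup of matrices whose first row is proportional to $\be^T$. For $t\ge0$, the map $h\mapsto a(-t)ha(t)$ does not expand $P^-$. In the coordinates $u_sh$, Haar measure on $G$ is the product of $ds$ and a right Haar measure on $P^-$.

Let $0<\xi<1$. Choose a smooth probability density $\phi_1$ on $\R^d$, supported in $I$, at $L^1$-distance $O(\xi)$ from $\one_I/|I|$. Choose a smooth probability density $\phi_2$ on $P^-$ supported within distance $\xi$ of the identity. We can do this so that $\phi(u_sh)=\phi_1(s)\phi_2(h)$ satisfies $\|\phi\|_\ell\ll(\sigma\xi)^{-C}$. Put
\[
\Phi(\Gamma(r)x)=[\Gamma:\Gamma(r)]\sum_{\gamma\in\Gamma(r)}\phi(g^{-1}\gamma x).
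\]
The lattice $\Z^ng$ has a basis of length $O(\lambda(\Gamma g)^{-C})$. So the number of nonzero terms in this sum is $O(\lambda(\Gamma g)^{-C})$. Hence $\int\Phi=1$ and $\mathcal S_\ell(\Phi)\ll(r/\sigma\xi\lambda(\Gamma g))^C$.

Unfolding, and writing $u_sha(t)=u_sa(t)\cdot a(-t)ha(t)$, we get
\[
\int\Phi(x)f(xa(t))\,dx=\frac1{|I|}\int_If(gu_sa(t))\,ds+O(\xi\|f\|_\ell).
\]
By the decay of matrix coefficients, the left side equals $\int f+O(e^{-\kappa_0t}\mathcal S_\ell(\Phi)\|f\|_\ell)$. Taking $\xi=\frac12e^{-\kappa_0t/(C+1)}$ proves the lemma.\qed

\end{document}
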